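# Mixed $q$-Gaussian algebras are biexact, but need not be free group factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Junge and Zeng proved that a mixed $q$-Gaussian algebra $\Gamma_Q$ with $\max|q_{ij}|<1$ has the weak\* completely contractive approximation property (w\*CCAP) and is strongly solid. We extend this to all finitely generated tracial Yang–Baxter deformations of norm less than one, and we add biexactness to the conclusion. We then show that the conclusion cannot be strengthened to isomorphism with a free group factor. In particular, for each $0<|q|<1$, the factor $\Gamma_q(\mathbb R^N)$ is not a free group factor when $N$ is finite and large enough, and infinitely many isomorphism classes occur as $N$ varies.

## 1. Introduction

Let $H=\mathbb C^N$, $N<\infty$, with basis $(e_i)$. A *twist* is a self-adjoint operator $T$ on $H\otimes H$ such that:

- $\|T\|<1$;
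- $T_1T_2T_1=T_2T_1T_2$, where $T_j$ acts on tensor legs $j,j+1$;
- $\langle T(e_a\otimes e_b),e_d\otimes e_c\rangle$ is invariant under cyclic permutations of $(a,b,c,d)$.

Bożejko and Speicher [BS] associate with $T$ a Fock space, creation operators $l_1,\dots,l_N$, and a tracial von Neumann algebra $\Gamma_T$ generated by $s_i=l_i+l_i^*$. For a real symmetric matrix $Q$ with $\max|q_{ij}|<1$, the twist $e_i\otimes e_j\mapsto q_{ij}e_j\otimes e_i$ gives the mixed $q$-Gaussian algebra $\Gamma_Q$, with
$$l_i^*l_j=\delta_{ij}+q_{ij}l_jl_i^* .$$
Constant $Q$ gives $\Gamma_q(\mathbb R^N)$.

### Previous results

*Structure.* Junge and Zeng [JZ] proved that $\Gamma_Q$ has the w\*CCAP and is strongly solid, extending Avsec's theorem [Av] for constant $q$. The w\*CCAP was later proved for $q$-Araki–Woods algebras [ABW] and their mixed versions [BMM]. For general twists, Nou [No] left the completely bounded approximation property open.

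For constant $q$, strong solidity now holds in infinite dimension [DP] and for all $q$-Araki–Woods factors [Is]. Also $\Gamma_q(\mathbb R^N)$ is biexact, by work of Shlyakhtenko, Kuzmin and Ding–Peterson [Sh, Ku, DP].

*Isomorphism class.* Guionnet and Shlyakhtenko [GS] proved $\Gamma_q(\mathbb R^N)\cong L(\mathbb F_N)$ when $|q|$ is small in terms of $N$. This was extended to small $Q$ in [NZ] and to small $T$ in [Ya]. With infinitely many generators, Caspers [Ca] distinguished $q\ne0$ from $q=0$, and Ding and Yang [DY] distinguished all values of $q$. Those proofs rest on the failure of the Akemann–Ostrand property, which does not occur for finite $N$. The finite-dimensional isomorphism problem beyond small $|q|$ is recorded as open in [DY].

### New results

The first theorem weakens the hypothesis of [JZ] and strengthens its conclusion.

**Theorem A.** *Let $T$ be any twist, with $\|T\|\le r<1$.*

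1. *The projection $\Pi_k$ of $\Gamma_T$ onto Wick words of length $k$ satisfies $\|\Pi_k\|_{cb}\le C_r(k+1)$, and $\Gamma_T$ has the w\*CCAP.*
2. *The algebra $C^*(l_1,\dots,l_N)$ is nuclear. The algebra $\Gamma_T$ satisfies the strong condition (AO), is biexact, and is strongly solid.*

So these algebras share the main structural properties of free group factors. The second theorem separates them from free group factors, and from one another.

**Theorem B.** *For each $r<1$ there is a constant $C_r$ with the following property. Let $p\in\{1,2,4,8,\dots\}$, $\kappa>0$ and $\max|q_{ij}|\le r$. Suppose that there are disjoint sets $I,J\subset\{1,\dots,N\}$ with*
$$|q_{ij}|\ge\kappa\quad(i\in I,\ j\in J),\qquad |I|=|J|\ge (C_r\kappa^{-56})^p .$$
*Then $\Gamma_Q$ is not isomorphic to*

1. *any interpolated free group factor $L(\mathbb F_t)$, $1<t\le\infty$;*
2. *any $\Gamma_T$, where $T$ is a twist on $\mathbb C^{N'}$ with $\|T\|^{2p}N'<1$.*

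**Corollary C.** *Let $0<|q|\le r<1$.*

1. *If $N\ge C_r'|q|^{-56}$, then $\Gamma_q(\mathbb R^N)$ is not an interpolated free group factor.*
2. *If $\Gamma_q(\mathbb R^N)\cong\Gamma_q(\mathbb R^{N'})$ with $N,N'\ge2$, then $N\le (N')^{C(q)}$. Thus each isomorphism class occurs only finitely often in the sequence $(\Gamma_q(\mathbb R^N))_N$.*
3. *If $\max|q_{ij}|\le r$, $N^{-2}\sum_{i,j}|q_{ij}|\ge\kappa>0$ and $N\ge N_0(r,\kappa)$, then $\Gamma_Q$ is not an interpolated free group factor.*

Part 2 contrasts with the case $q=0$, where isomorphism of all the factors has been announced [OAI]. We do not use that result. The exponent $56$ is not optimized. We do not settle the isomorphism problem for small $N$, and we do not address embeddings into free group factors.

### Methods

Theorem A uses the antipode of the braided tensor algebra, whose norm in degree $s$ is at most $r^{s(s-1)/2}$. Decay of this kind also underlies the conjugate variables of [MS, Ya]. As in [Ku], we obtain nuclearity through the gauge-invariant subalgebra.

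Theorem B is modelled on Popa's spectral gap and doubling argument [Po]. That argument starts from exact commutation relations. We have only approximate relations, with a fixed error, while the number of doublings needed is not controlled. The main new point, in Section 4, is that ultracontractivity corrects the error after each doubling. The averages $\frac1n\sum s_i(\cdot)s_i$ that we use appear in [BKS, BCKW, Ca, DY].

## 2. Fock space estimates

Fix a twist $T$ and $0<r<1$ with $\|T\|\le r$. Constants $C$ depend only on $r$.

### 2.1. Standard facts

We recall the construction from [BS]. For $\pi\in\mathfrak S_k$, define $T_\pi$ by substituting the $T_j$ for the transpositions $t_j=(j,j+1)$ in a reduced expression of $\pi$. The operator $P_k=\sum_\pi T_\pi$ is positive and invertible. Let $\mathcal F_k$ be $H^{\otimes k}$ with inner product $\langle P_k\cdot,\cdot\rangle$. Put $\mathcal F_0=\mathbb C\Omega$ and $\mathcal F=\bigoplus_k\mathcal F_k$.

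The left and right creation operators are $l_i\xi=e_i\otimes\xi$ and $l_i'\xi=\xi\otimes e_i$. The unital $*$-algebra generated by the $l_i$ is spanned by the monomials $l_vl_w^*$, where $v,w$ are words.

The vacuum state $\tau$ is a faithful trace on $\Gamma_T$, and $L^2(\Gamma_T)=\mathcal F$. Right multiplication by $s_i$ is $l_i'+l_i'^*$. Each vector of $\mathcal F_k$ equals $x\Omega$ for a unique polynomial $x$ in the $s_i$, called a *Wick word of length $k$*. For such $x$ we have the Haagerup–Bożejko inequality ([Bo]; [No, Section 3] for twists):
$$\|x\|\le C(k+1)\|x\|_2. \tag{2.1}$$
The constant does not depend on $N$.

### 2.2. Concatenation

Let $m_{a,b}:\mathcal F_a\otimes\mathcal F_b\to\mathcal F_{a+b}$ be the identity map of the underlying vector space. Write $\operatorname{Des}(\pi)=\{j:|t_j\pi|<|\pi|\}$. Decomposing $\mathfrak S_{a+b}$ into cosets of $\mathfrak S_a\times\mathfrak S_b$ gives
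$$P_{a+b}=(P_a\otimes P_b)R_{a,b},\qquad R_{a,b}=\sum_{\operatorname{Des}(\pi)\subset\{a\}}T_\pi .$$
Thus $m_{a,b}^*=R_{a,b}$ as a linear map, and $\|m_{a,b}\|^2$ is the spectral radius of $R_{a,b}$. It follows that
$$\|m_{a,b}\|^2\le\sum_{\operatorname{Des}(\pi)\subset\{a\}}r^{|\pi|}\le\prod_{s\ge1}(1-r^s)^{-1}. \tag{2.2}$$
In particular, $\sum_il_il_i^*\le C$ and $\sum_il_i'l_i'^*\le C$.

**Lemma 2.1.** *We have $l_im_{a,b}=m_{a+1,b}(l_i\otimes1)$ and, for $a\ge1$,*
$$\|l_i^*m_{a,b}-m_{a-1,b}(l_i^*\otimes1)\|\le Cr^a .$$

*Proof.* The first identity is clear, as is the second assertion when $b=0$. On $\mathcal F_k$ we have $l_i^*=(e_i^*\otimes1)R_{1,k-1}$, where
$$R_{1,k-1}=1+T_1+T_1T_2+\dots+T_1\cdots T_{k-1}.$$
Splitting this sum after $a$ terms shows that the difference in question is
$$(e_i^*\otimes m_{a,b-1})(T_1\cdots T_a\otimes1)(1\otimes m_{1,b-1}^*).$$
By the braid relation, $T_1\cdots T_a$ intertwines $P_a\otimes1$ with $1\otimes P_a$. Its norm as a map $\mathcal F_a\otimes H\to H\otimes\mathcal F_a$ therefore equals its undeformed norm, which is at most $r^a$. Now use (2.2). ∎

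Call an operator on $\mathcal F$ *exponentially small* if it changes degrees by a bounded amount and has norm $O(r^k)$ on $\mathcal F_k$. Such operators are compact. Lemma 2.1 with $b=1$, together with $[l_i,l_j']=0$, gives:

**(2.3)** The commutator of a $*$-polynomial in the $l_i$ with a $*$-polynomial in the $l_j'$ is exponentially small.

For $x:\mathcal F_b\to\mathcal F_a$ and $y:\mathcal F_{b'}\to\mathcal F_{a'}$, define
$$x*y=m_{a,a'}(x\otimes y)m_{b,b'}^* .$$
This product is associative. Write $1_k$ for the identity of $\mathcal F_k$, so that $1_0$ is the unit for $*$. Let $\pi_s$ be the longest element of $\mathfrak S_s$, and put $Z_s=(-1)^sT_{\pi_s}\in B(\mathcal F_s)$, with $Z_0=1_0$.

**Lemma 2.2.** *We have $\|Z_s\|\le r^{s(s-1)/2}$ and, for $k\ge1$,*
$$\sum_{s=0}^kZ_s*1_{k-s}=0=\sum_{s=0}^k1_{k-s}*Z_s .$$

*Proof.* The braid identity $T_{\pi_s}T_j=T_{s-j}T_{\pi_s}$ shows that $T_{\pi_s}$ commutes with $P_s$. Its deformed and undeformed norms therefore agree, which gives the bound.

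For $0\le j<k$, let $A_j$ be the sum of the $T_\pi$ over $\pi\in\mathfrak S_k$ with $\operatorname{Des}(\pi)=\{1,\dots,j\}$. Put $A_{-1}=A_k=0$. Write $\pi=\pi'\pi''$, with $\pi'\in\mathfrak S_s\times\mathfrak S_{k-s}$ and $\pi''$ minimal in its coset. Then $\operatorname{Des}(\pi')=\operatorname{Des}(\pi)\setminus\{s\}$. Hence
$$Z_s*1_{k-s}=(Z_s\otimes1)R_{s,k-s}=(-1)^s(A_{s-1}+A_s).$$
The first sum telescopes. The second identity is its mirror image. ∎

**Lemma 2.3.** $\sup_{a,b}\|m_{a,b}^{-1}\|<\infty$.

*Proof.* Fix $1\le a\le k$. Sum $1_i*Z_s*1_j$ over all $i+s+j=k$ with $i<a$. The first identity of Lemma 2.2 shows that the sum is zero. The second shows that the terms with $i+s<a$ add up to $1_k$. Therefore
$$1_k=-\sum_{\substack{i+s+j=k\\ i<a\le i+s}}m_{i,s,j}(1\otimes Z_s\otimes1)m_{i,s,j}^*,$$
where $m_{i,s,j}$ is threefold concatenation. For each term,
$$m_{a,k-a}^{-1}m_{i,s,j}=(m_{i,a-i}\otimes m_{i+s-a,j})(1\otimes m_{a-i,i+s-a}^{-1}\otimes1),$$
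and at most $s$ terms have a given $s$. So the finite, nondecreasing numbers $c_k=\max_{a+b\le k}\|m_{a,b}^{-1}\|$ satisfy
$$c_k\le C\sum_{s=1}^k s\,r^{s(s-1)/2}c_s .$$
Choose $s_0$ with $C\sum_{s>s_0}s\,r^{s(s-1)/2}\le\frac12$. Then $c_k\le2C\sum_{s\le s_0}sc_s$ for all $k\geq 1$. ∎

### 2.3. The rotation deformation

By a *deformation* of a tracial von Neumann algebra $M$ we mean a tracial algebra $\tilde M\supset M$ together with:

- a pointwise $\|\cdot\|_2$-continuous group $(\alpha_t)_{t\in\mathbb R}$ of trace-preserving automorphisms of $\tilde M$;
- a trace-preserving automorphism $\beta$ with $\beta|_M=\mathrm{id}$ and $\beta\alpha_t=\alpha_{-t}\beta$.

For $M=\Gamma_T$, the operator $\tilde T=T\otimes\text{flip}$ is a twist on $H\otimes\mathbb C^2=H\oplus H$ with the same norm as $T$. The first copy of $H$ generates a copy of $M$ in $\tilde M=\Gamma_{\tilde T}$.

In the Fock space of $\tilde T$, tensors with different numbers of letters from the second copy are orthogonal. So the projection $e_M$ onto $\mathcal F$ commutes with the first-copy creation operators, and $e_Ml=0$ for each second-copy creation operator $l$.

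For $o\in O(2)$, the operator $(1\otimes o)^{\otimes2}$ commutes with $\tilde T$. Hence $o$ induces a unitary of the Fock space and an automorphism of $\tilde M$. Rotations give $\alpha_t$, and $\operatorname{diag}(1,-1)$ gives $\beta$. This is the *rotation deformation* of $\Gamma_T$.

## 3. Proof of Theorem A

**Part 1.** Write a Wick word of length $k$ as $x=\sum c_{vw}l_vl_w^*$. Compressing $\alpha_t(x)$ by $e_M$ gives
$$E_M\alpha_t(x)=\sum c_{vw}(\cos t)^{|v|+|w|}l_vl_w^* .$$
Evaluation at $\Omega$ also gives $E_M\alpha_t(x)=(\cos t)^kx$. Comparing powers of $\cos t$, we see that $x$ is a combination of monomials with $|v|+|w|=k$.

For $y:\mathcal F_b\to\mathcal F_a$, put $\Psi(y)=\bigoplus_{j\ge0}y*1_j\in B(\mathcal F)$. By (2.2), $\|\Psi\|_{cb}\le C$. Moreover, $\Psi$ sends the rank-one operator $|e_v\rangle\langle e_w|$ to $l_vl_w^*$.

Suppose that $x=\sum_{a,b}\Psi(y_{a,b})$ is a finite sum. Its matrix blocks $\mathcal F_b\to\mathcal F_a$ are $x_{a,b}=\sum_jy_{a-j,b-j}*1_j$. Lemma 2.2 inverts this relation:
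$$y_{a,b}=\sum_{s\le\min(a,b)}x_{a-s,b-s}*Z_s .$$
Consequently, on polynomials,
$$\Pi_k(x)=\sum_{a+b=k}\ \sum_{s\le\min(a,b)}\Psi(x_{a-s,b-s}*Z_s).$$
The right side defines a normal map on $B(\mathcal F)$, with completely bounded norm at most $C(k+1)\sum_sr^{s(s-1)/2}$. This proves the bound on $\Pi_k$.

We finish with Haagerup's truncation argument. For $0<\lambda=\cos t<1$, the map $\sum_k\lambda^k\Pi_k=E_M\alpha_t$ is unital and completely positive, and the series converges in completely bounded norm. Take long partial sums, normalize them, and let $\lambda\to1$. This gives normal finite-rank complete contractions that converge to the identity pointwise in $\|\cdot\|_2$, hence point-weak\*.

**Part 2.** Let $\mathcal T=C^*(l_1,\dots,l_N)$. Let $\mathcal T_0$ be the fixed-point algebra of the gauge action $l_i\mapsto zl_i$, $|z|=1$. It is the closed span of the $l_vl_w^*$ with $|v|=|w|$.

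Put $m_k=\bigoplus_bm_{k,b}:\mathcal F_k\otimes\mathcal F\to\mathcal F$. In an orthonormal basis of $\mathcal F_k$, this is a finite row whose entries lie in $\mathcal T$ and have gauge degree $k$. By (2.2) and Lemma 2.3, the spectra of all the $m_k^*m_k$ lie in one compact subset of $(0,\infty)$. Thus
$$v_k=m_k(m_k^*m_k)^{-1/2}$$
is an isometry onto $\bigoplus_{j\ge k}\mathcal F_j$, again with entries in $\mathcal T$ of degree $k$.

Since $1-v_1v_1^*$ is the vacuum projection, $\mathcal T$ contains the compact operators. Therefore
$$B_k=\bigoplus_{j<k}B(\mathcal F_j)\ \oplus\ v_k(B(\mathcal F_k)\otimes1)v_k^*$$
is a finite-dimensional subalgebra of $\mathcal T_0$.

Let $x=l_vl_w^*$ with $|v|=|w|$, and put $x_k=x|_{\mathcal F_k}$. Lemma 2.1 gives
$$\|xm_k-m_k(x_k\otimes1)\|\to0,$$
and likewise for $x^*$. Hence $\|[m_k^*m_k,x_k\otimes1]\|\to0$. The uniform spectral bounds allow us to replace $m_k^*m_k$ by its inverse square root. Thus
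$$\|xv_k-v_k(x_k\otimes1)\|\to0,$$
and $\operatorname{dist}(x,B_k)\to0$. So $\mathcal T_0$ is AF. A C\*-algebra with a compact group action is nuclear if its fixed-point algebra is nuclear [BO, Theorem 4.5.2]. Hence $\mathcal T$ is nuclear.

The strong condition (AO) [HI, Definition 2.6] asks for a weakly dense exact unital C\*-subalgebra $A\subset M$ and a nuclear C\*-algebra $A\subset\mathcal C\subset B(L^2M)$ that commutes with the right action of $A$ modulo compact operators. By (2.3), we may take $A=C^*(1,s_1,\dots,s_N)$ and $\mathcal C=\mathcal T$.

Finally, Ding and Peterson [DP] prove that the strong condition (AO) implies biexactness, and that a finite, weakly amenable, biexact von Neumann algebra is strongly solid. ∎

## 4. Rigidity from approximate relations

This section does not use Fock space. Fix $K\ge1$, $0<\kappa\le1$, and disjoint finite sets $I,J$ of the same size. Put $V=I\cup J$, $I'=J$ and $J'=I$. Fix real numbers $\sigma_{ij}=\sigma_{ji}$, for $i\in I$ and $j\in J$, with $|\sigma_{ij}|\le\kappa^{-1}$.

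We write $\mathbb E_{i\in L}$ for the average over a set $L$, and
$$\|z_i\|_{2,L}=\big(\mathbb E_{i\in L}\|z_i\|_2^2\big)^{1/2}.$$
In this section, $\lesssim$ hides constants depending only on $K$.

**Definition.** A family $(x_i)_{i\in V}$ of self-adjoint elements of a tracial von Neumann algebra $(\tilde M,\tau)$ is an *$\varepsilon$-frame* if the following hold for $L=I$ and $L=J$.

**(F1)** $\|x_i\|\le K$ and $1-\varepsilon\le\mathbb E_{i\in L}x_i^2\le1$.

**(F2)** For all families $(h_j)_{j\in L'}$ in $\tilde M$,
$$\big\|\mathbb E_{j\in L'}\,h_j(\sigma_{ij}x_ix_j-x_jx_i)\big\|_{2,L}\le\varepsilon\|h_j\|_{2,L'} .$$

**(F3)** For all positive $w,z\in\tilde M$,
$$\mathbb E_{i\in L}\,\tau(wx_izx_i)\le(K\|w\|_1+\varepsilon\|w\|_2)\|z\|_2 .$$

Trace-preserving automorphisms of $\tilde M$ send $\varepsilon$-frames to $\varepsilon$-frames. By (F1) and Cauchy–Schwarz,
$$\|\mathbb E_{i\in L}x_iz_i\|_2\le\|z_i\|_{2,L}. \tag{4.1}$$

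If two frames are $\delta$-close, then $\mathbb E\,x_iy_i$ is within $O(\delta+\varepsilon)$ of $1$. The next lemma improves the exponent of $\delta$ after a unitary conjugation.

**Lemma 4.1.** *Let $0<\delta\le\frac12$ and $\varepsilon=\delta^2$. Let $x,y$ be $\varepsilon$-frames with $\|x_i-y_i\|_{2,V}\le\delta$. Then there is a unitary $u\in\tilde M$ such that*
$$\|\mathbb E_{i\in V}\,x_iuy_iu^*-1\|_2\lesssim\kappa^{-1/2}\delta^{10/9}.$$

*Proof.* Put $S_L(z)=\mathbb E_{i\in L}x_izy_i$ and $S=\frac12(S_I+S_J)$. By (F1), these maps are contractions for the operator norm and self-adjoint contractions on $L^2(\tilde M)$. We must find a unitary $u$ with $\|Su-u\|_2$ small.

*Step 1: an almost fixed contraction.* Set $\rho=\delta^{8/9}$ and $k=\lceil\delta^{-2/9}\rceil$, so that $k\delta^2\le2\rho^2$. Define
$$c=\Big(\frac{\mathrm{id}+S}{2}\Big)^k(1),\qquad b_L=S_Lc,\qquad b=Sc,\qquad w=1-b^*b .$$
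The elements $c,b_L,b$ are contractions, and $0\le w\le1$.

The spectral measure $\mu$ of $S$ at the vector $1$ satisfies
$$\int(1-s)\,d\mu(s)=1-\mathbb E_{i\in V}\tau(x_iy_i)\le\varepsilon+\delta^2/2\le2\delta^2 .$$
For $f(s)=(\frac{1+s}2)^k$ on $[-1,1]$ we have
$$(1-s)f^2\le\frac1k,\qquad (1-f)^2\le\frac k2(1-s),\qquad 1-s^2f^2\le3k(1-s).$$
The spectral theorem now gives
$$\|Sb-b\|_2\lesssim\delta/\sqrt k\le\delta^{10/9},\qquad\|1-c\|_2\lesssim\rho,\qquad\tau(w)\lesssim\rho^2. \tag{4.2}$$
By (4.1), $\|1-S_L1\|_2\lesssim\delta$. Hence also
$$\|1-b_J\|_2\lesssim\rho,\qquad\|cy_i-x_ic\|_{2,I}\lesssim\rho. \tag{4.3}$$

*Step 2: $b$ is very close to a unitary.* Define the seminorm $\|z\|_w=\|zw^{1/2}\|_2\le\|z\|_2$, and define $\|z_i\|_{w,L}$ by averaging squares as before. Inequality (4.1) also holds for these seminorms. Condition (F3) for $y$, together with (4.2), gives
$$\|zy_i\|_{w,L}^2=\mathbb E_{i\in L}\tau(wy_iz^*zy_i)\lesssim\rho^2\|z\|\,\|z\|_2\qquad(z\in\tilde M). \tag{4.4}$$

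For $i\in I$, put $\Sigma_i(z)=\mathbb E_{j\in J}\sigma_{ij}x_jzy_j$. By (4.1) and (4.4),
$$\|\Sigma_i(z)\|_w^2\lesssim\kappa^{-2}\rho^2\|z\|\,\|z\|_2. \tag{4.5}$$
Apply (F2) to $y$ with $h_j=x_jc$. Also apply it to $x$ with $h_j=y_jc^*$, and take adjoints. We obtain
$$\|\Sigma_i(cy_i)-b_Jy_i\|_{2,I}\le\varepsilon,\qquad\|\Sigma_i(x_ic)-x_ib_J\|_{2,I}\le\varepsilon .$$
Put $\gamma=\kappa^{-1}\rho^{3/2}$, and note that $\varepsilon\le\gamma$. Use (4.5) with $z=cy_i-x_ic$ and average over $i$. By (4.3), this gives
$$\|b_Jy_i-x_ib_J\|_{w,I}\lesssim\gamma .$$
Next use (4.4) with $z=1-b_J$ and with $z=c-b_J$. It follows that
$$\|y_i-x_ib_J\|_{w,I}\lesssim\gamma,\qquad\|cy_i-x_ib_J\|_{w,I}\lesssim\gamma .$$

The first of these estimates and (F1) give $\|1\|_w-\|b_J\|_w\lesssim\gamma$. In the second, multiply on the left by $x_i$ and average. By (4.1) and (F1), this gives $\|b_I-b_J\|_w\lesssim\gamma$. Since $b=\frac12(b_I+b_J)$, we conclude that
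$$\|1\|_w-\|b\|_w\lesssim\gamma .$$
Also $\|b\|_w\le\|1\|_w\lesssim\rho$. Therefore
$$\|w\|_2^2=\tau\big(w(1-b^*b)\big)=\|1\|_w^2-\|b\|_w^2\lesssim\rho\gamma=\kappa^{-1}\delta^{20/9}.$$

Since $\tilde M$ is finite, $b=u|b|$ for some unitary $u$. Then $\|u-b\|_2=\|1-|b|\|_2\le\|w\|_2$, and
$$\|Su-u\|_2\le\|Sb-b\|_2+2\|w\|_2\lesssim\kappa^{-1/2}\delta^{10/9}. \qquad ∎$$

Now let $M\subset\tilde M$ be a von Neumann subalgebra, and put $E^\perp=\mathrm{id}-E_M$. We consider frames $x$ in $\tilde M$ with one further property.

**(F4)** All $x_i$ lie in $M$. Moreover, for $L\in\{I,J\}$, scalars $|\lambda_i|\le\kappa^{-1}$ and $\xi\in L^2(\tilde M)\ominus L^2(M)$,
$$\|\mathbb E_{i\in L}\lambda_ix_i\xi x_i\|_2\le\varepsilon\|\xi\|_2 .$$

**Lemma 4.2.** *Let $x,y$ be $\varepsilon$-frames, where $x$ satisfies (F4). Put $\theta=\varepsilon+\|\mathbb E_{i\in V}x_iy_i-1\|_2$. Then*
$$\|E^\perp y_i\|_{2,V}\lesssim\theta/\kappa .$$

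*Proof.* Write $\approx$ for equality up to an error $\lesssim\theta/\kappa$. The error is measured in $\|\cdot\|_2$, or in $\|\cdot\|_{2,L}$ for families indexed by $i\in L$. Put
$$h_i=y_i-x_i,\qquad a_L=\mathbb E_{i\in L}x_iy_i,\qquad d_L=a_L-1,\qquad g_L=-d_L-d_L^* .$$
Each $a_L$ is a contraction. Together with (F1), this gives
$$\mathbb E_{i\in L}h_i^2\le g_L,\qquad d_L^*d_L\le g_L .$$
Since $\|d_I+d_J\|_2\le2\theta$ and $g_I,g_J\ge0$, we have $\|g_L\|_2\le\|g_I+g_J\|_2\le4\theta$. In particular,
$$d_I\approx-d_J,\qquad d_L^*\approx-d_L,\qquad\|d_{L'}h_i\|_{2,L}^2\le\tau(g_{L'}g_L)\le16\theta^2. \tag{4.6}$$

For $i\in L$ and $j\in L'$, expand
$$x_jy_ix_j=x_jy_iy_j+y_jy_ix_j-y_jy_iy_j+h_jy_ih_j .$$
Multiply by $\sigma_{ij}$ and average over $j$. The average of the last term is self-adjoint and lies between $\pm K\kappa^{-1}g_{L'}$. It is therefore $\approx0$, because $-g\le z\le g$ implies
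$$\tau(g^2)-\tau(z^2)=\tau((g-z)(g+z))\ge0.$$
To the other three terms apply (F2) for $y$, or its adjoint. Using (F1) and (4.6), we get
$$\mathbb E_{j\in L'}\sigma_{ij}x_jy_ix_j\approx a_{L'}y_i+y_ia_{L'}^*-y_i\approx y_i+d_{L'}x_i-x_id_{L'} .$$

Apply the $M$-bimodular map $E^\perp$. By (F4), the left side becomes $\approx0$. With
$$\zeta_L=E^\perp d_L=\mathbb E_{i\in L}x_iE^\perp y_i,$$
we obtain
$$E^\perp y_i\approx x_i\zeta_{L'}-\zeta_{L'}x_i\qquad(i\in L). \tag{4.7}$$
Multiply (4.7) on the left by $x_i$ and average. By (4.1), (F1) and (F4), this yields $\zeta_L\approx\zeta_{L'}$. But (4.6) gives $\zeta_L\approx-\zeta_{L'}$. So both are $\approx0$, and (4.7) proves the lemma. ∎

**Proposition 4.3.** *There is $c_0=c_0(K)\in(0,\frac14]$ such that the following holds with $\varepsilon=c_0\kappa^{27}$. Let $(\tilde M,\alpha,\beta)$ be a deformation of $M$, and let $x$ be an $\varepsilon$-frame in $\tilde M$ satisfying (F4). Then, for every $t\in\mathbb R$,*
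$$\Delta(t):=\inf_{u\in\mathcal U(\tilde M)}\|E^\perp(u\alpha_t(x_i)u^*)\|_{2,V}<\sqrt\varepsilon/2 .$$

*Proof.* Put $\delta=\sqrt\varepsilon$. The assertion holds for small $t$ by continuity. It suffices to show that $\Delta(t)<\delta/2$ implies $\Delta(2t)<\delta/2$.

Choose $u$ such that $z_i=u\alpha_t(x_i)u^*$ satisfies $\|E^\perp z_i\|_{2,V}<\delta/2$. Since $\beta$ fixes $M$, we have $\|z_i-\beta(z_i)\|_{2,V}<\delta$. Also $\beta(z_i)=\phi(x_i)$, where $\phi=\operatorname{Ad}\beta(u)\circ\alpha_{-t}$. Therefore
$$y_i:=\phi^{-1}(z_i)=v\alpha_{2t}(x_i)v^*,\qquad v=\alpha_t(\beta(u)^*u),$$
is an $\varepsilon$-frame with $\|y_i-x_i\|_{2,V}<\delta$.

Conjugate $y$ by the unitary from Lemma 4.1, and apply Lemma 4.2 to the resulting frame. We get
$$\Delta(2t)\lesssim\kappa^{-3/2}\delta^{10/9}=c_0^{1/18}\delta .$$
For small enough $c_0$, this gives $\Delta(2t)<\delta/2$. ∎

## 5. Proof of Theorem B

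An $M$-bimodule is *weakly coarse* if the associated representation of $M\odot M^{op}$ is continuous for the minimal tensor norm. Given a deformation of $M$, put $\mathcal K=L^2(\tilde M)\ominus L^2(M)$. We say that the deformation has *order $p$* if:

**(D1)** the $p$-fold Connes tensor power $\mathcal K^{\otimes_Mp}$ is weakly coarse;

**(D2)** $L^2(\tilde M)$ is weakly coarse for the actions $a\cdot\xi\cdot b=a\xi\alpha_{\pi/2}(b)$.

We show that the algebras listed in Theorem B have such deformations, and that $\Gamma_Q$ does not.

### 5.1. Existence of deformations

**Lemma 5.1.** *Every interpolated free group factor has a deformation of order $1$.*

*Proof.* Let $A=L^\infty[0,1]$. Let $B$ be generated by one, or by countably many, free semicircular elements, and let $B'$ be a second copy. Put $M_0=A*B$ and $\tilde M_0=A*B*B'$. Let $\alpha_t$ and $\beta$ fix $A$, and let them act on $B*B'$ by rotation and reflection of the semicircular generators.

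By the reduced word decomposition, $L^2(\tilde M_0)\ominus L^2(M_0)$ is a multiple of the coarse bimodule. This gives (D1). Also $\tilde M_0=M_0*_A\alpha_{\pi/2}(M_0)$. So the bimodule in (D2) has the form $L^2(M_0)\otimes_A\mathcal L$ for an $A$-$M_0$ bimodule $\mathcal L$. It is weakly coarse because $A$ is amenable.

Every interpolated free group factor has the form $fM_k(M_0)f$ for a projection $f\in M_k(A)$. The amplified deformation fixes $f$, so it restricts to this corner. Conditions (D1) and (D2) pass to amplifications and corners. ∎

The next argument uses Schatten-class estimates for bimodule coefficients, as in [Av, JZ].

**Lemma 5.2.** *If $T$ is a twist on $\mathbb C^{N'}$ and $\|T\|^{2p}N'<1$, then the rotation deformation of $M=\Gamma_T$ has order $p$.*

*Proof.* Suppose that a vector $\xi$ in a bimodule satisfies $\langle a\xi b,\xi\rangle=\tau(\Phi(a)b)$, where $\Phi$ is Hilbert–Schmidt on $L^2(M)$. This functional on $M\odot M^{op}$ is the pairing with a vector of $L^2(M)\otimes L^2(M)$, so it is min-continuous. A bimodule with a total set of such vectors is therefore weakly coarse.

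Choose $r_0>\|T\|$ with $r_0^{2p}N'<1$, and apply Section 2 to $\tilde T$ with $r_0$ in place of $r$. Let $\xi\in\tilde M$ be a polynomial with $E_M\xi=0$, and let $R$ be right multiplication by $\xi$. On $L^2(M)$, the map $\Phi_\xi(a)=E_M(\xi^*a\xi)$ equals $e_M\xi^*Re_M$.

For each monomial $z=l_vl_w^*$, the operator
$$e_MzRe_M-(e_Mze_M)(e_MRe_M)$$
is exponentially small. There are three cases:

- If $v$ contains a second-copy letter, then $e_Mz=0$.
- If $w$ contains one, then $ze_M=0$, and (2.3) applies.
- Otherwise $z$ commutes with $e_M$.

Since $e_M\xi^*e_M=0$, it follows that $\Phi_\xi$ is exponentially small.

The vectors $\xi_1\otimes\dots\otimes\xi_p$ formed from such polynomials are total in $\mathcal K^{\otimes_Mp}$. The corresponding map is $\Phi_{\xi_p}\cdots\Phi_{\xi_1}$. It has norm $O(r_0^{pk})$ on $\mathcal F_k$, which has dimension $(N')^k$. So it is Hilbert–Schmidt, and (D1) follows.

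For (D2), let $\xi\in\tilde M$ be any polynomial. Left or right multiplication by a generator changes the number of first-copy letters by at most one. Hence $a\mapsto E_{\alpha_{\pi/2}(M)}(\xi^*a\xi)$ vanishes on $\mathcal F_k$ for large $k$. It has finite rank, and (D2) follows. ∎

### 5.2. Passing from a tensor power to the bimodule

Let $(x_i)_{i\in L}$ be self-adjoint elements of $M$ with $\mathbb E_{i\in L}x_i^2\le1$. For an $M$-bimodule $\mathcal H$, let $\nu(\mathcal H)$ be the supremum of the norms of the operators
$$\xi\mapsto\mathbb E_{i\in L}\lambda_ix_i\xi x_i,\qquad|\lambda_i|\le1 .$$
The following is a relative form of Haagerup's Cauchy–Schwarz inequality.

**Lemma 5.3.** $\nu(\mathcal H)^2\le\nu(\mathcal H\otimes_M\overline{\mathcal H})$.

*Proof.* Let $\mathcal N$ be the commutant of the right $M$-action on $\mathcal H\oplus L^2(M)$, with its canonical semifinite trace $\operatorname{Tr}$. The left action embeds $M$ in $\mathcal N$. If $f,e$ are the projections onto the two summands, then as bimodules
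$$fL^2(\mathcal N)e=\mathcal H,\qquad fL^2(\mathcal N)f=\mathcal H\otimes_M\overline{\mathcal H},\qquad eL^2(\mathcal N)e=L^2(M).$$

Take unit vectors $\xi=v|\xi|$ and $\eta=v'|\eta|$ in $fL^2(\mathcal N)e$. Then $\operatorname{Tr}(\eta^*x_i\xi x_i)$ is the trace of the product of
$$|\eta|^{1/2}v'^*x_iv|\xi|^{1/2}\qquad\text{and}\qquad|\xi|^{1/2}x_i|\eta|^{1/2}.$$
Hence
$$|\operatorname{Tr}(\eta^*x_i\xi x_i)|\le\operatorname{Tr}(|\eta^*|x_i|\xi^*|x_i)^{1/2}\operatorname{Tr}(|\eta|x_i|\xi|x_i)^{1/2}.$$
Here $|\xi^*|,|\eta^*|$ are unit vectors in the $f$-corner, and $|\xi|,|\eta|$ are unit vectors in the $e$-corner. Average over $i$, apply Cauchy–Schwarz, and use $\nu(L^2(M))\le1$. ∎

### 5.3. The generators form a frame

Let $Q,I,J,r,\kappa,p$ be as in Theorem B. Put $n=|I|=|J|$, and $\sigma_{ij}=1/q_{ij}$ for $i,j$ on opposite sides. Constants $C$ again depend only on $r$.

Since $\sum l_il_i^*\le C$, for any contractions $B_i$ and $L\in\{I,J\}$ we have
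$$\|\mathbb E_{i\in L}l_iB_i\|\le Cn^{-1/2},\qquad\|\mathbb E_{i\in L}B_il_i^*\|\le Cn^{-1/2}. \tag{5.1}$$
The same holds for the $l_i'$, and after tensoring with an identity. Thus, for $z_i\in\Gamma_Q$,
$$\|\mathbb E_{i\in L}z_i\otimes s_i^{op}\|_{\min}\le Cn^{-1/2}\max_i\|z_i\|. \tag{5.2}$$

Since $s_i^2=1+l_i^2+l_i^{*2}+(1+q_{ii})l_il_i^*$, inequality (5.1) gives
$$\|\mathbb E_{i\in L}s_i^2-1\|\le\eta:=Cn^{-1/2}.$$
Put $x_i=s_i/\sqrt{1+\eta}$ for $i\in V=I\cup J$.

**Lemma 5.4.** *Suppose that $M=\Gamma_Q$ has a deformation of order $p$. Then $x$ satisfies (F1)–(F4) in $\tilde M$, with $K$ depending only on $r$, for every $\varepsilon\ge C\kappa^{-1}n^{-1/(2p)}$.*

*Proof.* Condition (F1) follows from the normalization.

*Condition (F2).* For $i\in L$ and $j\in L'$, the commutation relations give
$$A_{ji}:=\sigma_{ij}s_is_j-s_js_i=\sigma_{ij}l_il_j-l_jl_i+(\sigma_{ij}-q_{ij})l_il_j^*+\sigma_{ij}l_i^*l_j^*-l_j^*l_i^* .$$
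The terms $l_jl_i^*$ have cancelled.

Regard each of the five remaining terms as an $n\times n$ matrix with row index $j$. For the first three, every row has norm at most $C/\kappa$, because $\sum_il_il_i^*\le C$. For the last two, every column has norm at most $C/\kappa$, because $\sum_jl_jl_j^*\le C$. Hence $\|A\|_{M_n(M)}\le C\sqrt n/\kappa$.

For any $h_j\in\tilde M$,
$$\sum_i\Big\|\sum_jh_jA_{ji}\Big\|_2^2\le\|A\|^2\sum_j\|h_j\|_2^2 .$$
This gives (F2) with constant $\|A\|/n\le C\kappa^{-1}n^{-1/2}$.

*Condition (F4).* The adjoint identifies $\overline{\mathcal K}$ with $\mathcal K$. Since $p$ is a power of two, we can iterate Lemma 5.3. By (D1) and (5.2),
$$\nu(\mathcal K)\le\nu(\mathcal K^{\otimes_Mp})^{1/p}\le Cn^{-1/(2p)}. \tag{5.3}$$
This gives (F4).

*Condition (F3).* On $L^2(M)=\mathcal F$ we have $[l_i^*,l_i']=D_i$, where
$$D_i(e_{j_1}\otimes\dots\otimes e_{j_k})=q_{ij_1}\cdots q_{ij_k}\,e_{j_1}\otimes\dots\otimes e_{j_k}.$$
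Words with different multisets of letters are orthogonal, so $\|D_i|_{\mathcal F_k}\|\le r^k$. By (2.1), the operator $D=\mathbb E_{i\in L}D_i$ satisfies
$$\|D:L^2(M)\to M\|\le C\sum_k(k+1)r^k\le C .$$

On $L^2(M)$, the map $z\mapsto s_izs_i$ equals
$$D_i+l_i(l_i'+l_i'^*)+(l_i'+l_i'^*)l_i^* .$$
Use (5.1) on $L^2(M)$ and (5.3) on $\mathcal K$. For all $z\in\tilde M$ we obtain
$$\big\|\mathbb E_{i\in L}x_izx_i-(1+\eta)^{-1}D(E_Mz)\big\|_2\le Cn^{-1/(2p)}\|z\|_2 .$$
Pairing with $w$ gives (F3). ∎

### 5.4. Conclusion

*Proof of Theorem B.* The algebra $\Gamma_Q$ is a factor [SW], so any isomorphism with one of the listed algebras preserves the trace. Suppose that such an isomorphism exists. By Lemma 5.1 or Lemma 5.2, $M=\Gamma_Q$ then has a deformation of order $p$. In the first case we replace $p$ by $1$, which preserves the hypothesis on $n$.

Let $\varepsilon=c_0\kappa^{27}$ be as in Proposition 4.3. If $C_r$ is large enough, then $n\ge(C_r\kappa^{-56})^p$ implies
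$$C\kappa^{-1}n^{-1/(2p)}\le\varepsilon .$$
By Lemma 5.4 and Proposition 4.3, there is a unitary $u\in\tilde M$ such that $y_i=u\alpha_{\pi/2}(x_i)u^*$ satisfies $\|E^\perp y_i\|_{2,V}^2<\varepsilon/4$. Put $z_i=E_M(y_i)$. Then
$$\|z_i\|_{2,V}^2\ge1-\varepsilon-\varepsilon/4>\tfrac12 .$$
On the other hand, (D2) and (5.2) give
$$\|z_i\|_{2,V}^2=\big\langle\mathbb E_{i\in V}z_i\,u\,\alpha_{\pi/2}(x_i),\,u\big\rangle\le\|\mathbb E_{i\in V}z_i\otimes x_i^{op}\|_{\min}\le Cn^{-1/2}.$$
For large $C_r$, this is a contradiction. ∎

*Proof of Corollary C.* For part 1, take $p=1$, $\kappa=|q|$ and $|I|=|J|=\lfloor N/2\rfloor$.

For part 2, let $p$ be the least power of two with $|q|^{2p}N'<1$. Then $p=O_q(\log N')$, and Theorem B forces $\lfloor N/2\rfloor<(C_r|q|^{-56})^p$.

For part 3, at least $\kappa N^2/2-N$ ordered pairs $i\ne j$ satisfy $|q_{ij}|\ge\kappa/2$. By the Kővári–Sós–Turán theorem [KST], for fixed $n$, a graph on $N$ vertices with no complete bipartite subgraph $K_{n,n}$ has $o(N^2)$ edges. So for large $N$, Theorem B applies with $\kappa/2$ in place of $\kappa$. ∎
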